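\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{rema}[thm]{Remark}
\newtheorem*{mthm}{Main Theorem}
\newcommand{\Gal}{\mathrm{Gal}}\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Res}{\mathrm{Res}}\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}\newcommand{\A}{\mathbb{A}}
\newcommand{\cG}{\mathcal{G}}\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fg}{\mathfrak{g}}\newcommand{\ol}{\overline}
\begin{document}
\title{The Mumford--Tate conjecture at Hodge generic points\\ of exceptional Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $(G,X)$ be a Shimura datum with $G/\Q$ adjoint and absolutely simple of type $E_6$ or $E_7$. We prove that the canonical $\ell$-adic Galois representation at every Hodge generic algebraic point has open image in $G(\Q_\ell)$, for every prime $\ell$. For Weil restrictions of groups of these types we prove that the image is Zariski dense in every geometric simple factor, and that it is open unless the set of non-compact real places comes from a proper subfield. The proof uses a $p$-adic interpolation determinant on Hecke translates and needs no moduli interpretation.
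\end{abstract}

\section*{Introduction}
Let $(G,X)$ be a Shimura datum with $G$ adjoint. An algebraic point $x$ of the Shimura variety gives representations $\rho_{x,\ell}:\Gal(k)\to G(\Q_\ell)$, where $k$ is a number field. The point is \emph{Hodge generic} if its Mumford--Tate group is $G$, and \emph{$\ell$-Galois generic} if $\rho_{x,\ell}$ has open image.

For the cohomology of a smooth projective variety, Petersen \cite{Pe} showed that after a finite and an abelian base change every finite simple quotient of the $\ell$-adic image is $\Z/\ell$ or of Lie type in characteristic $\ell$. His result does not say which groups occur. The expected answer is the Mumford--Tate conjecture. For Shimura varieties it predicts that Hodge generic points are Galois generic (cf.\ \cite{Pi2}, \cite{UY}, \cite{CK}). The following is known.

\begin{itemize}
\item[(K1)] Galois generic points exist, by Serre's form of Hilbert irreducibility \cite[10.6]{Se2}. This gives no information about a prescribed point.
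\item[(K2)] For data of abelian type the problem is part of the Mumford--Tate conjecture for abelian varieties. The main known cases, such as those in \cite{Pi1}, rest on Faltings's isogeny theorem.
\item[(K3)] For the exceptional types $E_6$ and $E_7$, the $\rho_{x,\ell}$ are de Rham (\cite{LZ}, \cite{DLLZ}) and form a compatible system (\cite{KP}, \cite{HKKP}). Canonical integral models exist at large primes (\cite{BST}, \cite{MY}).
\end{itemize}

The exceptional varieties are not known to carry families of motives, and even the analogue of Faltings's theorem appears as a conjecture in \cite[Conj.\ 7.3.14]{MY}. We address the following question.

\emph{Is every Hodge generic algebraic point of an exceptional Shimura variety $\ell$-Galois generic?}

Write $G=\Res_{F/\Q}G_0$ with $F$ totally real and $G_0$ absolutely simple. Let $\Sigma$ be the set of real places of $F$ at which $G_0$ is not compact. Call $\Sigma$ \emph{primitive} if it is not the full preimage of a set of real places of a proper subfield of $F$. This holds, for example, if $F=\Q$ or $|\Sigma|=1$.

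\begin{mthm} (cf.\ Theorem \ref{main}) Let $G_0$ be adjoint of type $E_6$ or $E_7$, let $x$ be a Hodge generic algebraic point, and let $\ell$ be any prime. Then the image of $\rho_{x,\ell}$ is Zariski dense in every simple factor of $G_{\ol\Q_\ell}$. If $\Sigma$ is primitive, then the image is open in $G(\Q_\ell)$.
\end{mthm}

For $F=\Q$ this determines the finite simple quotients of the images over $k_{\rm ab}$, for a set of primes of density one (Corollary \ref{cor}). We do not prove openness for imprimitive $\Sigma$, nor an adelic statement (Remark \ref{limits}).

The proof has three parts. (1) We connect $x$, by $p$-adic analytic spaces on which the prime-to-$p$ tower is trivial, to a special point whose torus contains a Frobenius torus of $x$. The method goes back to Tate and to Kisin \cite{Ki3}; see also \cite{KMS} and, for $\mu$-ordinary points, \cite{BST}. Much more general CM lifting results of Lee and Madapusi are announced in \cite{MY}; we prove the case we need directly. (2) If the Galois image is too small, then after a totally real extension of $F$ there is a large Galois stable set of Hecke translates of $x$ that is $p$-adically close to a proper special subvariety. On a congruence cover, half of all modular forms of a suitable weight vanish to very high order along one lift of that subvariety. This contradicts the product formula. The determinant is in the style of Laurent and Bombieri--Pila, and the zero estimate follows the pattern of Masser--W\"ustholz and Philippon. Enlarging $F$ to obtain more Shimura subvarieties is a device from the construction of canonical models by Borovoi and Milne. (3) A short calculation with subgroups of $E_6$ and $E_7$ finishes the proof.

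\begin{center}{\bf Notation}\end{center}
Throughout, $G=\Res_{F/\Q}G_0$ has real rank at least $2$, and $G_0$ is adjoint and absolutely simple of rank at least $2$. The rank conditions hold for types $E_6$ and $E_7$. Let $\Sh=\varprojlim \Sh_K$ be the canonical model over the reflex field $E\subset\ol\Q\subset\C$. Its complex points are the classes $[h,g]\in G(\Q)\backslash X\times G(\A_f)$.

Let $x\in\Sh(\ol\Q)$, let $K$ be neat, and let $k\supset E$ be a number field over which the image of $x$ in $\Sh_K$ is rational. Define $\rho_x:\Gal(k)\to K$ by $\sigma(x)=x\rho_x(\sigma)$. Let $G_{x,\ell}$ be the identity component of the Zariski closure of the image of $\rho_{x,\ell}$. Enlarging $k$ does not change $G_{x,\ell}$, and replacing $x$ by $xg$ conjugates it.

We write $\mu$ for the Hodge cocharacter, with the sign appropriate to the realization in question. For each embedding $\iota:k\to\ol\Q_\ell$, the representation $\rho_{x,\ell}$ is Hodge--Tate at $\iota$, with cocharacter in the class $\iota(\mu)$ (\cite{LZ}, \cite{DLLZ}). Hence $G_{x,\ell}$ contains, over $\ol\Q_\ell$, a cocharacter in every Galois conjugate of the class of $\mu$.

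\section{Preliminaries on roots and subgroups}
The first result will be used to lift isogenies to characteristic zero.

\begin{lemm}\label{roots}
Let $\mu_1,\mu_2$ be minuscule coweights of a root system. Let $\lambda,\lambda'$ be Weyl conjugate coweights with $\mu_1-\mu_2=\lambda-\lambda'$. Then there are strongly orthogonal roots $\beta_1,\dots,\beta_s$ with $\langle\beta_i,\mu_1\rangle=\langle\beta_i,\lambda\rangle=1$ and $\mu_1-\mu_2=\sum\beta_i^\vee$.
\end{lemm}

{\em Proof.} We use induction on the length of $\delta=\mu_1-\mu_2$. If $\delta\ne0$, then $\lambda$ and $\lambda'$ lie in no common closed chamber. So some root $\beta$ satisfies $\langle\beta,\lambda\rangle\ge1$ and $\langle\beta,\lambda'\rangle\le-1$. As $\langle\beta,\delta\rangle\le2$, we get $\langle\beta,\delta\rangle=2$ and $\langle\beta,\lambda\rangle=\langle\beta,\mu_1\rangle=1$. Reflecting $\mu_1$ and $\lambda$ in $\beta$ replaces $\delta$ by the shorter vector $\delta-\beta^\vee$, which is orthogonal to $\beta$.

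Write $\delta-\beta^\vee=\sum_{i\ge2}\beta_i^\vee$ by induction. Then $1+\langle\beta_i,\beta^\vee\rangle=\langle\beta_i,\mu_1\rangle\le1$, while $\sum_{i\geq 2}\langle\beta,\beta_i^\vee\rangle=0$. Hence every $\beta_i$ is orthogonal to $\beta$. Finally $\beta+\beta_i$ is not a root, since it pairs to $2$ with $\mu_1$. Put $\beta_1=\beta$.\hfill$\Box$

\begin{prop}\label{subgroups}
Let $\mathbf G$ be adjoint of type $E_6$ or $E_7$ over an algebraically closed field of characteristic zero. Let $M\subsetneq\mathbf G$ be a connected simple subgroup with trivial centre which contains a non-trivial minuscule cocharacter $\mu$ of $\mathbf G$. Then $Z_{\mathbf G}(M)^0$ is not a torus.
\end{prop}

{\em Proof.} Let $V$ be a minuscule representation of $\mathrm{Lie}\,\mathbf G$. For $E_7$, the eigenvalues of $\mu$ on $V$ are $\frac32,\frac12,-\frac12,-\frac32$, with multiplicities $1,27,27,1$. For $E_6$ we choose $V$ so that they are $\frac43,\frac13,-\frac23$, with multiplicities $1,16,10$.

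The cocharacter $\mu$ is minuscule for $M$. Let $\omega$ be the fundamental weight at the corresponding node. Let $U\subset V$ be the irreducible constituent under $\mathrm{Lie}\,M$ containing the top eigenline. Since this eigenspace is a line, $U$ has highest weight $a\omega$ for some $a\ge1$. Put $r=\langle\omega-w_0\omega,\mu\rangle$. Then $a\langle\omega,\mu\rangle=\frac32$ and $ar\le3$ for $E_7$, while $a\langle\omega,\mu\rangle=\frac43$ and $ar\le2$ for $E_6$. The relevant values are:
$$\begin{array}{c|cccccc}
&A_{p+q-1}&B_n,D_n\ (\text{vector})&C_n&D_n\ (\text{spinor})&E_6&E_7\\ \hline
\langle\omega,\mu\rangle&pq/(p+q)&1&n/2&n/4&4/3&3/2\\
r&\min(p,q)&2&n&\lfloor n/2\rfloor&2&3
\end{array}$$
In $E_7$ this leaves $C_3$, $D_6$, and type $A$ with $(p,q)=(1,1),(1,3),(3,3),(2,6)$. In $E_6$ it leaves type $A$ with $(p,q)=(1,2),(2,4)$.

As $M$ has trivial centre, the centre of its simply connected cover acts on $V$ by scalars. This excludes $A_7$, where both $U=\Lambda^2$ and its dual occur. For $D_6$ and the two cases of type $A_5$, there is a further constituent on which $\mu$ has only two eigenvalues. It is the standard representation or its dual, and its central character differs from that of $U$. So these cases are excluded too.

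In the remaining cases, consider the non-trivial irreducible representations of the adjoint group $M$ with $\mu$-weights in $\{-1,0,1\}$. Their dimensions, and the multiplicities of the weight $1$, are
$$A_1:(3,1),\qquad A_2:(8,2),\qquad A_3:(15,3),(20,6),\qquad C_3:(21,6),(14,3).$$
The weight $1$ has multiplicity $16$ in $\mathfrak e_6$ and $27$ in $\mathfrak e_7$. So $Z_{\mathbf G}(M)$ has dimension $78-64=14$ for $A_2$, and $133-81=52$ for $A_1$. For $C_3$ the adjoint representation occurs, so the non-trivial constituents have total dimension at most $119$. For $A_3$ their total dimension has the form $135-10b\le133$, so it is at most $125$. In all cases $\dim Z_{\mathbf G}(M)$ exceeds the rank of $\mathbf G$.\hfill$\Box$

\section{Frobenius tori and special points}
Fix $x\in\Sh(\ol\Q)$ and a neat level $K=\prod K_p$. We use three known facts.

{\bf (F1)} Let $v$ be a place of $k$ outside a finite set, and $p$ its residue characteristic. Then $\rho_{x,\ell}$ is unramified at $v$ for all $\ell\ne p$, and $\rho_{x,p}$ is crystalline at $v$. In all these realizations, Frobenius has the same characteristic polynomial on $\mathrm{Lie}\,G$, with rational coefficients (\cite{KP}, \cite{HKKP}).

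{\bf (F2)} For large $p$ the geometric monodromy of the special fibre is Zariski dense in $G$, by tame specialization. So the roots of these polynomials have absolute value $1$ by \cite{Laf}. By (F1) they are units away from $p$, with slopes in a fixed finite set. Serre's results on Frobenius tori therefore apply (\cite{Se1}; see also \cite[\S3]{Pi1}). The rank of $G_{x,\ell}$ is independent of $\ell$. After enlarging $k$, all the Zariski closures are connected. For a set of places $v$ of density one, the semisimple part of Frobenius then generates a Zariski dense subgroup of a maximal torus of $G_{x,\ell}$, for all $\ell\neq p$. Call such places \emph{good}.

For the third fact let $p$ be large, with $G_{\Q_p}$ split and $K_p=\cG(\Z_p)$ for a split model $\cG$. A \emph{lattice} over a finite extension $k'/\Q_p$ means a crystalline $\cG(\Z_p)$-torsor $\Lambda$ of Hodge type $\mu$. A \emph{crystal} over a finite field $\kappa$ means a $\cG$-torsor over $W=W(\kappa)$ with a Frobenius of type $\mu$. An \emph{isogeny} is an isomorphism after inverting $p$.

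Lattices are equivalent to $\cG$-Kisin modules of type $\mu$ (\cite{Ki1}, \cite{Ki2}). These are given by elements of $\cG(\mathfrak S)\mu(e)\cG(\mathfrak S)$, where $\mathfrak S=W[[u]]$ and $e$ is the Eisenstein polynomial of a uniformizer. They are also equivalent to the apertures over $\mathcal O_{k'}$ of \cite{GM} and \cite{MY} (cf.\ \cite{It}). Reduction modulo $u$ gives the crystal $D(\Lambda)$, up to a Frobenius twist which we suppress, and $D(\Lambda)[1/p]=D_{\rm cris}(\Lambda[1/p])$. In these terms the existence of limpid integral canonical models \cite{MY} gives the following.

{\bf (F3)} For large $p$, the variety $\Sh_K$ has a smooth model $\mathcal S$ of finite type at each place above $p$. The prime-to-$p$ tower extends to a tower of finite \'etale covers of $\mathcal S$ with $G(\A_f^p)$-action. A point of $\Sh_K(k')$ is integral if and only if its $p$-adic torsor is crystalline. Each $\bar y\in\mathcal S(\kappa)$ has a crystal $D(\bar y)$, compatibly with prime-to-$p$ Hecke correspondences. If $k'$ has residue field $\kappa$, then taking the $p$-adic torsor is a bijection from the lifts of $\bar y$ in $\mathcal S(\mathcal O_{k'})$ to the isomorphism classes of pairs $(\Lambda,\ D(\Lambda)\cong D(\bar y))$.

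\begin{lemm}\label{lift}
Every isogeny $D\to D'$ of crystals over $\kappa$ is induced by an isogeny of lattices over $W[1/p](\sqrt{-p})$.
\end{lemm}

{\em Proof.} By the Cartan decomposition we may suppose that the crystals are given by elements $b$ and $\lambda(p)^{-1}b\lambda(p)$ of $\cG(W)\mu(p)\cG(W)$, and the isogeny by $\lambda(p)$. Let $o$ be the base vertex of the building of $G(W[1/p])$, and put $o'=\lambda(p)o$. Since $\mu$ is minuscule, each of the pairs $\{o,bo\}$ and $\{o',bo'\}$ lies in a closed facet. So all four vertices lie in one apartment. After $\sigma$-conjugating $b$ by an element fixing $o$ and $o'$, this is the standard apartment. Thus
$$bo=\mu_1(p)o,\qquad bo'=(\lambda+\mu_2)(p)o,$$
with $\mu_1,\mu_2$ conjugate to $\mu$, and with $\lambda'=\lambda+\mu_2-\mu_1$ conjugate to $\lambda$.

Take $\beta_1,\dots,\beta_s$ from Lemma \ref{roots}. They define a homomorphism $j:\mathrm{SL}_2^s\rtimes\mathbb G_m\to\cG$ that is $\mu_1$ on $\mathbb G_m$. We view its source as the group of $s$-tuples in $\mathrm{GL}_2$ with a common determinant. Put $e=u^2+p$ and
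$$m=\begin{pmatrix}u&p\\-1&u\end{pmatrix},\qquad m'=\begin{pmatrix}u&1\\-p&u\end{pmatrix},\qquad \Phi=j(m,\dots,m),$$
with $\Phi=\mu_1(e)$ if $s=0$. As $\langle\beta_i,\lambda\rangle=1$, we have $\lambda(p)^{-1}\Phi\lambda(p)=j(m',\dots,m')$. Both $m$ and $m'$ have determinant $e$ and a unit entry. So both $\Phi$ and $\lambda(p)^{-1}\Phi\lambda(p)$ lie in $\cG(\mathfrak S)\mu(e)\cG(\mathfrak S)$.

At $u=0$, the element $\Phi$ is $\mu_1(p)$ times a representative of $\prod s_{\beta_i}$, and this Weyl element takes $\lambda$ to $\lambda'$. Hence $b=\Phi(0)g$ with $g$ fixing $o$ and $o'$. The Kisin modules $\Phi g$ and $\lambda(p)^{-1}\Phi g\lambda(p)$, with the isogeny $\lambda(p)$, give the required lift.\hfill$\Box$

Choose a good place $v_0$. Then choose a good place $v$ above a large prime $p$ which splits completely in $k$ and in the field generated by the Frobenius eigenvalues at $v_0$, and at which $G$ is split. The Frobenius torus of $v_0$ is a split maximal torus of $G_{x,p}$. So the reductive quotient of $G_{x,p}$ is split. Let $\bar x\in\mathcal S(\mathbb F_p)$ be the reduction of $x$ at $v$.

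\begin{lemm}\label{cm}
There is a lattice $\Lambda_0$ over a finite extension of $\Q_p$ with the following properties. The crystal $D(\Lambda_0)$ is isogenous to the base change of $D(\bar x)$. Every automorphism of $D(\Lambda_0)$ over a finite field preserves the Hodge filtration.
\end{lemm}

{\em Proof.} The crystalline Frobenius $b$ of $x$ is a $\Q_p$-point of the inner form of $G_{x,p}$ defined by $D_{\rm cris}$. By (F1) and (F2), its semisimple part generates a maximal torus $S$ of that form. The torus $S$ acts on the isocrystal, and the Newton cocharacter $\nu$ is a $\Q_p$-rational fractional cocharacter of $S$. We claim that $S$ has a cocharacter $\mu_S$, conjugate to $\mu$ in $G$, whose Galois average is $\nu$ (cf.\ \cite[\S1.1]{KMS}).

To see this, pass to the split reductive quotient $M$ of $G_{x,p}$ and trivialize the fibre functor over $\breve\Q_p$. Let $\mu_M$ be the Hodge cocharacter in $M$; it is minuscule. Our isocrystal comes from an $M(\Q_p)$-valued crystalline representation, so $b\in B(M,\mu_M)$ (\cite[Thm.\ 9.5.10]{DOR}, \cite{Wi}). By \cite{Ga}, $b$ is $\sigma$-conjugate to an element of $M(\breve\Z_p)\mu_M(p)M(\breve\Z_p)$.

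Move the maximal split subtorus $S_1$ of $S$ into the standard split torus of $M$. Then $b$ lies in the Levi subgroup $M_1=Z_M(S_1)$. The Iwasawa decomposition gives a Weyl conjugate $\mu'$ of $\mu_M$ with $\langle\eta,\mu'\rangle=\mathrm{ord}_p\,\eta(b)=\langle\eta,\nu\rangle$ for all characters $\eta$ of $M_1$. Conjugate $\mu'$ within $M_1$ to a cocharacter $\mu_S$ of $S$. The characters $\eta$ are $\Q_p$-rational on $S$ and separate the points of $X_*(S_1)_\Q$. This proves the claim.

Give the $G$-isocrystal $D(\bar x)[1/p]$ the filtration defined by $\mu_S$. In any representation, the determinant of an $S$-stable subisocrystal is a $\Q_p$-rational character of $S$. Its Hodge and Newton numbers therefore agree. The Harder--Narasimhan filtration is $S$-stable, so the filtered isocrystal is weakly admissible. By Colmez--Fontaine it is admissible. The class of the resulting $G$-torsor over $\Q_p$ depends only on $b$ and the class of $\mu$ \cite{Wi}. It is trivial for $x$, and hence here. We obtain a crystalline representation in $G(\Q_p)$. It lands in $\cG(\Z_p)$ after a finite extension, which gives $\Lambda_0$.

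An automorphism over a finite field commutes with a power of $b$. It therefore commutes with $S$, and so with $\mu_S$.\hfill$\Box$

By an analytic map to $\Sh/K_p$ we mean a compatible system of analytic maps over $\C_p$ to the finite levels. The cocompactness argument in the next proof is Tate's.

\begin{prop}\label{link}
Fix $\ell$. After replacing $x$ by a Hecke translate, there are a prime $p\ne\ell$, an embedding $\ol\Q\subset\C_p$, a compact open subgroup $K_p$, a maximal torus $T\subset G$ over $\Q$, and a point $z=[h,1]$ with $h$ factoring through $T_{\mathbb R}$, such that the following hold.
\begin{enumerate}
\item[(a)] $T_{\Q_\ell}$ contains a maximal torus of $G_{x,\ell}$.
\item[(b)] There are an open polydisc $\mathbb B$, a connected finite \'etale cover $\mathcal C$ of an open disc, and analytic maps $\beta:\mathbb B\to\Sh/K_p$ and $\psi:\mathcal C\to\Sh/K_p$, with $\beta(0)=z$ and $\psi(c)=x$ for some $c\in\mathcal C(\C_p)$. On some closed disc $V_1\subset\mathcal C$, the map $\psi$ factors through $\beta$.
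\end{enumerate}
\end{prop}

{\em Proof.} Take $v\nmid\ell$ as above, and an embedding $\ol\Q\subset\ol\Q_p$ inducing it. By Lemma \ref{lift}, the isogeny of Lemma \ref{cm} lifts to an isogeny of lattices $\Lambda_1\to\Lambda_2$. By (F3), $\Lambda_1$ belongs to a lift $u_1$ of $\bar x$. Then $\Lambda_2$ belongs to a Hecke translate $u_2$ of $u_1$ at $p$. The point $u_2$ is integral, and its reduction $\bar y$ has crystal $D(\Lambda_0)$. Let $z$ be the lift of $\bar y$ given by $\Lambda_0$.

The prime-to-$p$ tower is trivial over the residue polydiscs of $\bar x$ and $\bar y$. So we can transport the prime-to-$p$ level structure of $x$ to $u_1$, $u_2$, $\bar y$ and $z$ in turn. Let $k'/\Q_p$ be a finite extension over which all these points are defined at level $K$, and let $\kappa$ be its residue field. The Frobenius of $\kappa$ acts on all of them by the same element of $G(\A_f^p)$.

Choose $\ell'\ne p$ such that $G$ is split over $\Q_{\ell'}$ and the Frobenius eigenvalues at $v$ lie in $\Q_{\ell'}$. Let $\pi\in K_{\ell'}$ be the Frobenius element and $J$ its centralizer. After enlarging $k'$, the semisimple part of $\pi$ lies in a split torus.

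Work in the $\ell'$-tower, and let $\Gamma\subset J(\Q_{\ell'})$ be the stabilizer of $\bar y$. For $g\in J(\Q_{\ell'})$, the point $\bar yg$ maps to the finite set $\mathcal S(\kappa)$. If $\bar yg'=\bar yga$ with $g,g'\in J(\Q_{\ell'})$ and $a\in K_{\ell'}$, then comparing Frobenius actions shows that $a$ commutes with $\pi$. Hence $\Gamma$ is cocompact in $J(\Q_{\ell'})$.

For $\gamma\in\Gamma$, the point $\bar y$ is $\kappa$-rational at level $K\cap\gamma K\gamma^{-1}$. So $\Gamma$ acts on the crystal $D(\Lambda_0)$ over $\kappa$. By Lemma \ref{cm}, the compact automorphism group of this crystal acts continuously on $\Lambda_0[1/p]$. A subgroup $\Gamma'\subset\Gamma$ of finite index therefore preserves $\Lambda_0$. By the bijection in (F3), it fixes $z$.

Identify $\ol\Q_p$ with $\C$ over $\ol\Q$ and write $z=[h,a]$. After conjugation by $a_{\ell'}$, the group $\Gamma'$ becomes a subgroup of $G(\Q)$ fixing $h$. Its Zariski closure $I$ has compact real points, so it is reductive. Moreover $I(\Q_{\ell'})$ is cocompact in the conjugate of $J(\Q_{\ell'})$. By \cite[9.3]{BT1}, $I_{\Q_{\ell'}}$ contains a maximal connected split solvable subgroup of this conjugate. The unipotent part of $\pi$ thus gives a central unipotent element of $I^0$, so it is trivial. It follows that $J$, and hence $I$, has maximal rank.

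Let $T\subset I$ be a maximal torus over $\Q$. It commutes with $h$, so $h$ factors through $T_{\mathbb R}$. Thus $z$ is special, and in particular algebraic. By the reciprocity law, $\rho_z$ takes values in $a^{-1}T(\A_f)a$ on an open subgroup. So this torus contains a power of $\rho_{x,\ell}(\mathrm{Frob}_v)$. Since $v$ is good, it contains a maximal torus of $G_{x,\ell}$.

Let $\mathbb B$ be the residue polydisc of $\bar y$, centred at $z$. In the residue polydisc of $\bar x$, take an open disc through $x$ and $u_1$. Pull back to it the Hecke correspondence at $p$ that relates $u_1$ to $u_2$. Let $\mathcal C$ be the component through $(u_1,u_2)$, and $\psi$ the second projection. The prime-to-$p$ level structures define lifts of both maps to $\Sh/K_p$, and these agree near $(u_1,u_2)$. If $c\in\mathcal C$ lies over $x$, then $\psi(c)$ is a Hecke translate of $x$ at $p$. Replace $x$ by this point. Finally, translate everything by $a^{-1}$ and conjugate $K_p$ accordingly.\hfill$\Box$

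Part (b) will be used through the following Schwarz lemma.

\begin{lemm}\label{schwarz}
Let $L$ be a line bundle with a continuous metric on a finite level of $\Sh/K_p$. There are $\theta,C>0$ with the following property. Let $f$ be a pair of sections of $\beta^*L^m$ and $\psi^*L^m$ which agree on $V_1$ and have norm at most $N$ everywhere. If $f$ vanishes to order $t$ at $0\in\mathbb B$, then $\|f(c)\|\le NC^me^{-\theta t}$.
\end{lemm}

{\em Proof.} Trivialize $L$ on a closed polydisc about $0$ which contains the image of $V_1$ in a strictly smaller concentric one. The ordinary Schwarz lemma gives an estimate of the required form on $V_1$.

Let $\xi$ be the boundary point of $V_1$, and $\xi'$ that of a small closed disc about $c$. Choose an affinoid $V\subset\mathcal C$ whose interior contains both discs and a path from $\xi$ to $\xi'$. Multiply $f$ by the $m$-th power of a fixed section of $L^{-1}$ on $V$ that is non-zero at $c$. We may then treat $f$ as a function, bounded by $N'=NC^m$.

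Fix a skeleton of $V$ with $\xi,\xi'$ among its vertices. If $f\neq0$, then $w=\log N'-\log|f|$ is non-negative and concave on edges. Its outgoing slopes along the skeleton have sum at most $0$ at each interior vertex (the slope formula, \cite{BPR}). So its value at a neighbour of an interior vertex is at most a constant times its value at that vertex. Following the path gives $w(\xi)\le C'w(\xi')\le C'w(c)$, with $C'$ independent of $f$.\hfill$\Box$

\section{Hecke translates and an interpolation determinant}
From now on $x=[h_x,a]$ is Hodge generic, and $p$, $z$, $T$ are as in Proposition \ref{link}. Write $T=\Res_{F/\Q}T_0$. Let $R_0\supset F$ be a totally real number field, with a place $\fl_0\mid\ell$ at which $G_0$ is split.

Choose a totally real quadratic extension $R/R_0$ in which $\fl_0$ splits, say into $\fl$ and $\fl'$. We also require that, for some rational prime splitting completely in $R_0$, one prime of $R_0$ above it is inert in $R$ and the others split. Then \emph{every proper subfield of $R$ lies in $R_0$}. Indeed, let $R'\not\subset R_0$ be a subfield, so that $R=R'R_0$. The unique prime of degree two of $R$ above that rational prime restricts to a prime of degree two of $R'$. It is the only prime above its restriction, so $[R:R']=1$.

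Let $(G',X')\supset(G,X)$ be the Shimura datum with $G'=\Res_{R/\Q}G_{0,R}$. Write $Y_K$ for its Shimura varieties and $d$ for their dimension. We regard $x$ and $z$ as points of this larger tower. In this section $K=\prod_wK_w\subset G'(\A_f)$ is a product over the finite places of $R$. We choose it to contain $K_p$, and to be so small at an auxiliary prime that every level differing from $K$ only above $\ell$ is neat. Enlarge $k$ so that $\rho_x(\Gal(k))\subset K$.

At every neat level the canonical bundle extends to an ample line bundle on the Baily--Borel compactification \cite{Mu}. This is compatible with the transition and Hecke maps. The compactification is normal, and its boundary has codimension at least two. Let $L$ be a power of this bundle that is very ample on $\ol Y_K$. A basis $(s_i)$ of its sections over $E$ defines metrics on $L$ at all places, and a height $\mathrm{ht}$.

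Fix compact open symmetric generating sets of $G_0(R_\fl)$ and $G_0(R_{\fl'})$, bi-invariant under $K_\fl$ and $K_{\fl'}$. \emph{Length} means word length for these sets. For a generator $g$, both $(s_i)$ and their translates by $g$ generate $L$ on the projective variety $\ol Y_{K\cap gKg^{-1}}$. By iteration we obtain:

\begin{itemize}
\item[$(*)$] If $g$ has length at most $r$, the canonical isomorphism $L_{yg}\cong L_y$ changes the norm at a place $w$ of $k$ by a factor at most $C_w^r$. Here $C_w=1$ for almost all $w$. In particular $\mathrm{ht}(yg)\le\mathrm{ht}(y)+O(r)$.
\end{itemize}

\begin{lemm}\label{bounded}
Let $g\in G'(\A_f)$. Let $W\subset X'$ be an irreducible component of the preimage, under $h\mapsto[h,g]$, of a closed algebraic subvariety at some finite level. Suppose that $h_x\in W$ and $\dim W<d$. Then
$$\Gamma_W=\{\gamma\in G_0(R):\ \gamma W=W,\ (g^{-1}\gamma g)_w\in K_w\text{ for all }w\ne\fl\}$$
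is bounded in $G_0(R_\fl)$.
\end{lemm}

{\em Proof.} The generic Mumford--Tate group of $W$ contains $G$ and is normalized by $\Gamma_W$. Put $\fg=\mathrm{Lie}\,G_0$. The operators $\mathrm{ad}\,\fg$ generate the ring $\mathrm{End}_F(\fg)$. So the Lie algebra of this group is $\fg\otimes_FR'$ for an $F$-subspace $R'\subset R$. The bracket shows that $R'$ is a field. As $G_0$ is adjoint, $\Gamma_W\subset G_0(R')$. If $R'\ne R$, then $\Gamma_W\subset G_0(R_0)$. It is bounded at $\fl'$, and hence at $\fl$.

Suppose that $R'=R$. Then $\dim W>0$, so the monodromy of $W$ is infinite. By Andr\'e's normality theorem \cite{An} it is Zariski dense in the $\Q$-simple group $G'$. Its closure in $G_0(R_\fl)$ is therefore open, because the Lie algebra of this closure is a non-zero ideal.

If $\Gamma_W$ were unbounded, its closure would contain the image $G_0(R_\fl)^+$ of the simply connected cover, by a theorem of Tits \cite{Pr}. The image of $W\times\{g\}$ in $Y_K$ would then contain $[h_x,gu]$ for all $u\in G_0(R_\fl)^+$. By strong approximation these points are dense in a component of $Y_K$. This contradicts $\dim W<d$.\hfill$\Box$

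Let $H_1\subset G_{0,R_\fl}$ be a non-trivial split connected semisimple subgroup. Let $B_r$ be the set of elements of length at most $r$ in the image of $H_1^{\rm sc}(R_\fl)$. Translation by $B_r$ preserves connected components. We have $B_rB_s\subset B_{r+s}$, and $|B_rK/K|$ grows exponentially in $r$. The next lemma is our zero estimate.

\begin{lemm}\label{zero}
There is a constant $C_0$ with the following property. Let $g_0\in G_0(R_\fl)$, and let $P$ be a non-zero section of $L^m$ on the component of $Y_K$ containing $xg_0$. If $P$ vanishes on $xg_0B_r$, then $r\le C_0(1+\log m)$.
\end{lemm}

{\em Proof.} Let $V(s)$ be the set of points $y$ of the tower, above this component, with $P(yb)=0$ for all $b\in B_s$. It is defined by sections of $L^m$ at the level $K^{(s)}=\bigcap_{b\in B_s}bKb^{-1}$, which has index $e^{O(s)}$ in $K$. By B\'ezout's inequality, the $L$-degrees of its irreducible components at that level have sum at most $m^de^{O(s+1)}$.

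Put $r_0=0$ and $r_{j+1}=\lceil C(r_j+1+\log m)\rceil$ with $C$ large. Suppose that $r\ge r_d$. Then $xg_0B_{r_d-r_j}\subset V(r_j)$. Let $d_j$ be the largest local dimension of $V(r_j)$ at a point of this subset. Since $d>d_0\ge\dots\ge d_d\ge0$, we have $d_j=d_{j+1}$ for some $j$.

Choose $[h_x,g]\in xg_0B_{r_d-r_{j+1}}$ at which $d_{j+1}$ is attained. Let $W\ni h_x$ be a component of that dimension of the preimage of $V(r_{j+1})$ in $X'\times\{g\}$. Put $K'=K^{(r_j)}$ and $s=r_{j+1}-r_j$. For $b\in B_s$, the image $W_b$ of $W\times\{gb\}$ in $Y_{K'}$ lies in $V(r_j)$ and meets $xg_0B_{r_d-r_j}$. So it is an irreducible component of $V(r_j)$.

We have $W_b=W_{b'}$ exactly when $gbK'$ and $gb'K'$ lie in one $\Gamma_W$-orbit. By Lemma \ref{bounded}, $\Gamma_W\subset gK''g^{-1}$ for a level $K''$ which differs from $K$ only at $\fl$. The image of $W\times\{g\}$ in $Y_{K''}$ has degree at least $1$. By the projection formula, $\deg W_b$ is this degree times the size of the $\Gamma_W$-orbit of $gbK'$. Summing over the distinct $W_b$ gives
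$$|B_sK/K|\le|B_sK'/K'|\le m^de^{O(r_j+1)}.$$
This is false for large $C$. Hence $r<r_d=O(1+\log m)$.\hfill$\Box$

Let $\rho_\fl$ be the component of $\rho_x$ in $G_0(R_\fl)=G_0(R_{0,\fl_0})$.

\begin{prop}\label{key}
Let $H\subsetneq G_{0,R_0}$ be a connected reductive subgroup containing $T_0$. There do not exist subgroups $U\rtimes M$ and $H_1$ of $G_{0,R_\fl}$, with $H_1$ as above, and a cocharacter $\chi$ over $R_\fl$, such that all of the following hold.
\begin{enumerate}
\item[(i)] An open subgroup of $\rho_\fl(\Gal(k))$ lies in $U\rtimes M$.
\item[(ii)] $\chi$ centralizes $M$, and $\chi(\ell)^{-n}u\chi(\ell)^n\to1$ for all $u\in U(R_\fl)$.
\item[(iii)] $M$ normalizes $H_1$, and both $H_1$ and $\chi$ lie in $H_{R_\fl}$.
\end{enumerate}
\end{prop}

{\em Proof.} Suppose that they exist. Enlarge $k$ so that $\rho_\fl(\sigma)=um$ with $m\in K_\fl$ for every $\sigma\in\Gal(k)$. The elements $u$ stay in a compact set. Put $g_r=\chi(\ell)^{Cr}$ for a large integer $C$. For $b\in B_r$, the element $(mb)^{-1}g_r^{-1}ug_r(mb)$ then lies in $K_\fl$. Hence $\rho_\fl(\sigma)g_rb\in g_r(mbm^{-1})K_\fl$, and so
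\begin{equation}\label{stable}
\rho_\fl(\sigma)\,g_rB_r\subset H(R_\fl)K_\fl\qquad\text{for all }\sigma\in\Gal(k).
\end{equation}
Let $n$ be a large integer. Below, $c$, $C$ and all implied constants are positive and independent of $n$ and $\sigma$.

{\bf Step 1: a cover.} Let $K_n=\bigcap bKb^{-1}$, where $b$ runs over the elements of $G_0(R_{\fl'})$ of length at most $n$. This is a normal subgroup of $K$, of index $\Delta\le e^{Cn}$.

We claim that the elements $g$ of its $\fl'$-component satisfy $\Ad(g)=1+O(e^{-cn})$. Let $\alpha$ be the highest root and $e_\alpha$ a root vector. Take $b=g'\alpha^\vee(\ell)^{-\lfloor cn\rfloor}$ with $g'\in K_{\fl'}$. Since $b^{-1}gb$ is bounded, $\Ad(g)$ preserves the line through $\Ad(g')e_\alpha$ up to $O(e^{-cn})$. These lines contain a projective frame. So $\Ad(g)$ is a unit scalar up to $O(e^{-cn})$, and the bracket shows that this scalar is $1+O(e^{-cn})$. This proves the claim.

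Put $H'=\Res_{R/\Q}H$. As $\dim H<\dim G_0$, the claim gives $[K:K_n(K\cap H')]\ge ce^{cn}$. Equivalently,
\begin{equation}\label{index}
[K\cap H':K_n\cap H']\le C\Delta e^{-cn}.
\end{equation}

{\bf Step 2: a non-zero determinant.} Fix an integer $r=O(n)$ with $r>C_0(1+\log 2\Delta^2)$. Let $Y^\circ$ be the component of $Y_{K_n}$ containing $xg_rB_r$. By strong approximation, it has degree $\delta\ge c\Delta$ over its image in $Y_K$.

The translates of the $s_i$ by the elements $b$ of Step 1 are sections of $L$ on $Y_{K_n}$. They separate the points of the fibre over a Hodge generic point of $Y_K$, because a Hodge generic point of $X'$ has trivial stabilizer in $G'(\Q)$. So there are $\delta$ monomials of degree $\Delta$ in these translates which, on $Y^\circ$, are linearly independent over the function field of the base.

Fix sections $t_0,\dots,t_d$ of $L$ on $\ol Y_K$, defined over $E$ and without common zero. Multiply the above monomials by all monomials of degree $\Delta$ in the $t_i$. We get sections $P_1,\dots,P_N$ of $L^{2\Delta}$ on $Y_{K_n}$, defined over $E$ and linearly independent on $Y^\circ$, with
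$$N=\delta\binom{\Delta+d}{d}\ge c\Delta^{d+1},\qquad\log N=O(n).$$
By $(*)$, after enlarging finitely many $C_w$, we have $\|P_i\|_w\le C_w^{n\Delta}$.

Apply Lemma \ref{zero} to the norm from $Y^\circ$ of a non-trivial linear combination of the $P_i$. It shows that no such combination vanishes on $xg_rB_r$. So there are $b_1,\dots,b_N\in B_r$ with
$$\Theta=\det\big(P_i(xg_rb_j)\big)\ne0\quad\text{in}\quad\bigotimes_jL^{2\Delta}_{xg_rb_j}.$$

{\bf Step 3: vanishing along a special subvariety.} Let $Z\subset Y_K$ and $Z_n\subset Y_{K_n}$ be the images of $H'(\mathbb R)h\times H'(\A_f)$, where $z=[h,1]$. They are finite unions of special subvarieties, of dimension $d'$ say. By \eqref{index}, $\deg Z_n\le C\Delta e^{-cn}$.

For each component of $Z$, fix sections $\partial_1,\dots,\partial_{d-d'}$ of $T_{Y_K}\otimes L^a$ that span its normal space at the generic point. Fix also a section $s$ of $L$ that does not vanish there. For a section $P$ of $L^m$ on $Y_{K_n}$, put $D_iP=s^{m+1}\partial_i(P/s^m)$. This is a regular section of $L^{m+a+1}$, and it extends to $\ol Y_{K_n}$ by normality.

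Let $Z'$ be an irreducible subvariety of $Y_{K_n}$ lying finitely over that component. If all $D^\alpha P$ with $|\alpha|<t$ vanish on $Z'$, then $P$ vanishes to order at least $t$ along $Z'$. Since $L$ is ample and globally generated, $h^0(\ol{Z'},L^j)\le j^{d'}\deg Z'+d'$. For $m=2\Delta$ and $t\ge\Delta$, this order of vanishing is therefore forced by at most $Ct^d\deg Z'$ linear conditions.

For $g\in K_{\fl'}$, sum over the components of $Z_ng$. The total number of conditions is at most $Ct^d\Delta e^{-cn}$. This is at most $N/2$ for some integer $t\ge\Delta$ with
\begin{equation}\label{order}
t\ge c\Delta e^{cn/d}.
\end{equation}
So, in the $N$-dimensional span of the $P_i$, a subspace of dimension at least $N/2$ vanishes to order $t$ at every point of $Z_ng$.

{\bf Step 4: the product formula.} Let $\sigma\in\Gal(k)$. By \eqref{stable}, we have $\sigma(xg_rb_j)=xh_jg$ in $Y_{K_n}$. Here $h_j\in H(R_\fl)$ has length $O(n)$, and $g\in K_{\fl'}$ is the $\fl'$-component of $\rho_x(\sigma)$, which does not depend on $j$.

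On the spaces $\mathbb B$ and $\mathcal C$ of Proposition \ref{link}, consider $f(y)=\det(P_i(yh_jg))$. By $(*)$ it is a section of $L^{2\Delta N}$ of norm at most $e^{Cn\Delta N}$. All the points $zh_jg$ lie on $Z_ng$. By Step 3 and a change of basis, $f$ vanishes to order at least $Nt/2$ at $z$. Lemma \ref{schwarz} and $(*)$ give
$$\log\|\sigma(\Theta)\|_{\C_p}\le Cn\Delta N-cNt.$$
As $\sigma$ is arbitrary, this bounds $\Theta$ at \emph{every} place above the place of $k$ defined by $\ol\Q\subset\C_p$. These places have total weight at least $1/[k:\Q]$. By Step 2, the other places contribute at most $Cn\Delta N$ in total. The weighted sum of $\log\|\Theta\|_w$ over all places equals $-2\Delta\sum_j\mathrm{ht}(xg_rb_j)$, which is at least $-Cn\Delta N$ by $(*)$. Hence $t\le Cn\Delta$. For large $n$ this contradicts \eqref{order}.\hfill$\Box$

\section{Open image results}
For $\tau:F\to\ol\Q_\ell$, let $G_\tau$ be the corresponding simple factor of $G_{\ol\Q_\ell}$.

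\begin{thm}\label{structure}
Let $x$ be Hodge generic, and let $M$ be a Levi factor of the image of $G_{x,\ell}$ in $G_\tau$. Then $M$ is simple with trivial centre, it contains a non-trivial minuscule cocharacter of $G_\tau$, and $Z_{G_\tau}(M)^0$ is a torus.
\end{thm}

{\em Proof.} Some Galois conjugate of $\mu$ is non-trivial in $G_\tau$. This gives the cocharacter, and shows that $M\ne1$.

Arrange the situation of Proposition \ref{link}. Write the image as $U\rtimes M$, with $U$ its unipotent radical. Levi factors are conjugate, so we may assume that $M$ has a maximal torus $S\subset T_{0,\tau}$. By the Borel--Tits theorem \cite{BT2}, $U\rtimes M$ lies in a parabolic subgroup whose unipotent radical contains $U$. The reductive group $M$ lies in a Levi subgroup of this parabolic. So there is a cocharacter $\chi$ that centralizes $M$ and contracts $U$.

Suppose that the theorem fails. We choose a closed subgroup $1\ne A\subset T_{0,\tau}$ and a connected semisimple group $H_1\ne1$ as follows, using the first case that applies.
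\begin{enumerate}
\item If $Z_{G_\tau}(M)^0$ is not a torus, let $H_1$ be its derived group and $A=S$.
\item If $M$ is a torus, then its centralizer is now $T_{0,\tau}$, which therefore contains $\chi$. Let $A$ be the kernel of a root and $H_1$ the corresponding subgroup of type $A_1$.
\item If $M$ has non-trivial centre, let $A$ be the centre and $H_1$ the derived group of $M$.
\item Otherwise $M$ has at least two simple factors. Let $H_1$ be one of them, and let $A$ be the intersection of $S$ with another.
\end{enumerate}
In every case $M$ normalizes $H_1$, and both $H_1$ and $\chi$ centralize $A$.

The group $T(\mathbb R)$ fixes $h$, so it is compact. Every complex conjugation therefore acts by $-1$ on the characters of $T_0$. Hence every closed subgroup of $T_{0,\tau}$, and in particular $A$, is defined over a totally real number field $R_0\supset F$ with an embedding in $\ol\Q_\ell$ extending $\tau$. Enlarge $R_0$, keeping it totally real, so that $U$, $M$, $\chi$ and $H_1$ are defined over its completion, and so that $G_0$ and $H_1$ split there.

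Put $H=Z_{G_{0,R_0}}(A)^0$. It is reductive and contains $T_0$. It is a proper subgroup, because $G_0$ has trivial centre. This contradicts Proposition \ref{key}.\hfill$\Box$

\begin{thm}\label{main}
Let $G_0$ be of type $E_6$ or $E_7$, let $x$ be Hodge generic, and let $\ell$ be any prime. Then $G_{x,\ell}$ surjects onto every $G_\tau$. If $\Sigma$ is primitive, then $\rho_{x,\ell}(\Gal(k))$ is open in $G(\Q_\ell)$.
\end{thm}

{\em Proof.} The first assertion follows from Theorem \ref{structure} and Proposition \ref{subgroups}.

Suppose that $G_{x,\ell}\ne G_{\Q_\ell}$. By the Goursat--Ribet lemma, its image in $G_\tau\times G_{\tau'}$ is the graph of an isomorphism for some $\tau\ne\tau'$. Then each Galois conjugate of $\mu$ is trivial at $\tau$ if and only if it is trivial at $\tau'$. So no Galois translate of $\Sigma$ separates $\tau$ from $\tau'$. Not being separated is a Galois invariant equivalence relation on the embeddings of $F$. Its classes are therefore the fibres of restriction to a subfield, which here is proper. The set $\Sigma$ is a union of classes, so it is not primitive.

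Finally, a Zariski dense compact subgroup of the semisimple group $G(\Q_\ell)$ is open. Indeed, its Lie algebra is an ideal with non-zero projection to every simple factor.\hfill$\Box$

\begin{coro}\label{cor}
In Theorem \ref{main}, let $F=\Q$. For a set of primes $\ell$ of density one, $\rho_{x,\ell}(\Gal(k_{\rm ab}))$ has exactly one finite simple quotient. It is the group $E_6(\ell)$, ${}^2E_6(\ell)$ or $E_7(\ell)$ attached to $G$ over $\mathbb F_\ell$.
\end{coro}

{\em Proof.} Apply Larsen's theorem \cite[Thm.\ 3.17]{La}, using (F1) and Theorem \ref{main}. For a set of primes $\ell\geq5$ of density one, the preimage of $\rho_{x,\ell}(\Gal(k))$ in $G^{\rm sc}(\Q_\ell)$ is hyperspecial. Its image in $G(\Q_\ell)$ is perfect, and it is normal in $\rho_{x,\ell}(\Gal(k))$ with abelian quotient. So it equals $\rho_{x,\ell}(\Gal(k_{\rm ab}))$. It is an extension of the stated simple group by a pro-$\ell$ group.\hfill$\Box$

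\begin{rema}\label{limits}{\em
For imprimitive $\Sigma$ we have not excluded a diagonal between two factors $G_\tau$ and $G_{\tau'}$. Doing so would be an isogeny theorem for exceptional Shimura varieties. We also do not know whether Corollary \ref{cor} holds for all large $\ell$. For classical groups, Theorem \ref{structure} does not imply the Mumford--Tate conjecture in general: it allows, for instance, $\mathrm{PGL}_6\subset\mathrm{PGSp}_{20}$.}
\end{rema}

\end{document}
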